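# Nondiscrete supergroups of Fuchsian and Kleinian groups: dense commensurators and arithmeticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenberg and Shalom asked whether a Zariski dense discrete group with dense commensurator must be an arithmetic lattice. We prove that it must for every Fuchsian group of critical exponent greater than $1/2$ and every Kleinian group of critical exponent greater than $1$. The group need not be finitely generated, lie in a lattice, or have algebraic traces. This answers the question for all Fuchsian groups with a parabolic element, and for all Kleinian groups which are not locally virtually free. We deduce which discrete groups in this range can be commensurated by a nondiscrete group generated by two parabolics.

## 1. Introduction.

Let $G$ be $PSL(2,\mathbb R)$ or $PSL(2,\mathbb C)$, and put $d=1$ or $d=2$ accordingly. Fix $o\in\mathbb H^{d+1}$ and write
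$$|g|=\mathrm{dist}(o,go),\qquad B_R=\{g\in G:|g|\le R\},\qquad B=B_1 .$$
A discrete group $\Gamma<G$ has *critical exponent*
$$\delta(\Gamma)=\limsup_{R\to\infty}R^{-1}\log\#(\Gamma\cap B_R)\in[0,d].$$
An element $g$ *commensurates* $\Gamma$ if $\Gamma\cap g\Gamma g^{-1}$ has finite index in both $\Gamma$ and $g\Gamma g^{-1}$. These elements form the *commensurator* of $\Gamma$.

Our starting point is Martin's study [23] of the nondiscrete groups among
$$\Gamma_z=\Big\langle \begin{bmatrix}1&1\\0&1\end{bmatrix},\begin{bmatrix}1&0\\z&1\end{bmatrix}\Big\rangle .$$
He shows that a conjugate of any given nonelementary two-parabolic group lies in $\Gamma_z$ for a dense set of $z$ outside the Riley slice. Mere containment in a dense group therefore says little about a discrete group. Commensuration is a much stronger relation. It arises, for instance, when $z$ is imaginary quadratic, since $\Gamma_z$ then commensurates its subgroup of integral matrices. The basic problem is due to Greenberg [16] and Shalom (see [8]).

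**Question.** *Is a Zariski dense discrete subgroup with dense commensurator an arithmetic lattice?*

### 1.1. Lattices and finitely generated groups.

For lattices, the positive answer is Margulis' commensurator criterion [22]. Greenberg [16] treated finitely generated Fuchsian groups. Leininger, Long and Reid [20] and Mj [25] treated finitely generated Kleinian groups. What remains are infinitely generated groups with full limit set.

### 1.2. Infinitely generated groups.

Koberda and Mj [19] dealt with certain normal subgroups of arithmetic lattices, and Fisher, Mj and van Limbeek [14] with all normal subgroups of lattices. These are the closest earlier results, and they start from an ambient lattice. Brody, Fisher, Mj and van Limbeek [8] survey the problem and show that a positive answer would settle several others.

## 2. Main result.

**Theorem 1.** *Let $\Gamma<G$ be discrete, with commensurator dense in $G$. If $\delta(\Gamma)>d/2$, then $\Gamma$ is an arithmetic lattice.*

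Equivalently, a hyperbolic $2$- or $3$-orbifold with dense commensurator is arithmetic unless the bottom of its spectrum is that of hyperbolic space. Infinite normal subgroups of lattices have $\delta>d/2$ [18], so in these dimensions the theorem contains that of [14]. We do not settle the case $\delta\le d/2$.

The number $d/2$ enters because two subsets of the $d$-sphere of larger dimension meet for a positive measure set of relative positions. For a typical bounded $y$, this gives many long $h_1,h_2$ with $h_1yh_2^{-1}$ again bounded. We take a set of bounded commensurating elements whose size is extremal for its complexity, and show that it can be chosen evenly spread in $G$. Unless $\Gamma$ is an arithmetic lattice, the products $h_1yh_2^{-1}$ then form a set which beats the extremal one.

Several tools are borrowed. Passing from rigidity at each place to arithmeticity is Margulis' scheme [22]. The treatment of products follows ideas in [1, 4, 26]. The flattening adapts the method of Bourgain and Gamburd [5], as developed in [3, 6]. The second moment estimates are of the kind used in intersection theorems for fractals [24].

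Below, $C$ and $c$ are positive constants which may change from line to line.

### 2.1. Schottky sets.

For a local field $F$, the group $PSL(2,F)$ acts on hyperbolic space or on a tree, and moves a base point $o$ a distance $|g|=2\log\|g\|$. Put $(a|b)=\frac12(|a|+|b|-|a^{-1}b|)$. We use two standard facts.

* $(a|b)\ge\min\{(a|x),(x|b)\}-C$.
* *Chains.* Suppose a broken geodesic has Gromov product at most $A$ at each corner, where $A\geq1$, and its segments other than the first and last have length at least $CA$. Then its corners lie within $CA$ of the geodesic joining its ends, and each corner loses at most $CA$ of length.

Write $a$ and $b$ in Cartan form, with right compact factor $k$ for $a$ and left compact factor $k'$ for $b$. Then
$$\|asb\|\ge\|a\|\,\|b\|\,|(ksk')_{11}|.\tag{1}$$
A subgroup is *nonelementary* if it contains two loxodromics without a common fixed point. This holds if it is unbounded and Zariski dense.

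**Lemma 1.** *A nonelementary $L<PSL(2,F)$ can be partitioned into finitely many "types" so that, for each ordered pair of types, some $u\in L$ satisfies $|aub|\ge|a|+|b|-C$ for all $a,b$ of those types.*

**Proof.** By irreducibility, each pair $(k,k')$ has $(kuk')_{11}\ne0$ for some $u\in L$. Apply compactness and (1). $\Box$

Call $Y\subset PSL(2,\mathbb C)$ *$R$-separated* if $|a^{-1}b|>R$ and $|ab^{-1}|>R$ for distinct $a,b\in Y$. Fix a large absolute constant $C_0$. A finite set $Y$ is a *Schottky set* if, for some $A\ge1$, it is $C_0A$-separated and
$$|a|>C_0A,\qquad \big||a|-|b|\big|<A,\qquad (a^{-1}|b)<A\qquad(a,b\in Y).$$
This is an open condition, and it is preserved by inversion.

**Lemma 2.**

1. *Let $L<PSL(2,\mathbb C)$ be nonelementary, and let $Y\subset L$ be $1$-separated with $|a|\le R$ on $Y$. Then $Y'u$ is a Schottky set for some $Y'\subset Y$ with $\#Y'\ge c\,\#Y/(R+1)-C$ and some $u$ in a fixed finite subset of $L$.*
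2. *Let $Y$ be a Schottky set. The positive words of length $i$ are distinct and $1$-separated. For fixed $a\ne b$ in $Y$, so are the words $h^{-1}a^{-1}bh'$ with $h,h'\in Y^i$. If $h,h'\in Y^i$ first differ in the $k$th letter, then $(h|h')\le k\max_{a\in Y}|a|+C$.*

**Proof.** For (1), pass to one type and one unit interval of lengths. Take $u$ from Lemma 1, discard the boundedly many short elements, and thin by a bounded factor.

For (2), regard $a^{-1}b$ as one letter. Since $(a^{-1}b|a^{-1})$ and $(b^{-1}a|b^{-1})$ are large, each word in question traces a chain, as does its inverse. Suppose two words have endpoints within distance $1$. Their first differing letters have lengths within $A$ of each other, so they move $o$ to points within $CA$ of each other. This contradicts separation. The last assertion follows from the chain traced by $h^{-1}h'$. $\Box$

**The set-up.** Let $\Gamma$ be as in Theorem 1, and let $\mathcal C\supset\Gamma$ be a dense subgroup of its commensurator. Lemma 2 gives a Schottky set $\Sigma\subset\Gamma$ and a number $\alpha>d/2$ with
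$$\#\Sigma\ge e^{\alpha T},\qquad T=\max_{a\in\Sigma}|a| .$$
Put $H=\langle\Sigma\rangle$. For a uniformly random $h\in\Sigma^i$, Lemma 2 also gives
$$\mathbb P\{(h|x)\ge\ell\},\ \ \mathbb P\{(h^{-1}|x)\ge\ell\}\ \le\ Ce^{-\alpha\ell}\qquad(x\in G,\ \ell\ge0).\tag{2}$$

Every dense subgroup of $G$ contains a dense free group of rank two [7]. The normal closure of $\Sigma$ in $\mathcal C$ is dense. Hence $\Sigma$ and finitely many of its $\mathcal C$-conjugates generate a dense group $\Delta$.

Replace $\Gamma$ by $\Gamma\cap\Delta$. It suffices to prove that this group is an arithmetic lattice. Each generator of $\Delta$ has a power in $\Gamma$, so the modular homomorphism $g\mapsto\#(\Gamma g\Gamma/\Gamma)/\#(\Gamma\backslash\Gamma g\Gamma)$ is trivial on $\Delta$:
$$\#(\Gamma g\Gamma/\Gamma)=\#(\Gamma\backslash\Gamma g\Gamma).\tag{3}$$

We record three elementary facts. Each coset of $\Gamma$ meets $B$ in boundedly many points. By density, any element of $B_R$ is moved into $B$ by an element of $\Delta$ of word length $O(R+1)$. Finally, $O(e^{dR})$ translates of $B_{1/2}$ cover $B_R$, so independent identically distributed $q,q'\in B_R$ satisfy
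$$\mathbb P\{q^{-1}q'\in B\}\ge ce^{-dR}.\tag{4}$$

### 2.2. The traces are algebraic.

**Lemma 3.** *Let $\sigma:\Delta\to PSL(2,F)$ have nonelementary image, with $\sigma(\Delta\cap B)$ bounded. Then $F$ is archimedean, and $\mathrm{tr}^2\circ\sigma$ equals $\mathrm{tr}^2$ or its complex conjugate.*

**Proof.** The closure of the graph of $\sigma$ projects properly onto $G$. The kernel is compact and normalised by $\sigma(\Delta)$. It therefore centralises each loxodromic of $\sigma(\Delta)$, and so is trivial. Thus $\sigma$ extends to a nontrivial continuous homomorphism on $G$. As $G$ is connected, $F$ is archimedean. The extension is conjugate in $PSL(2,\mathbb C)$ to the inclusion or its complex conjugate. $\Box$

**Theorem 2.** *The traces of $\Delta$ are algebraic.*

**Proof.** Suppose $\mathrm{tr}^2g$ is transcendental. The $\overline{\mathbb Q}$-Zariski closure of the tuple of generators is an irreducible variety of representations on which $\mathrm{tr}^2g$ is not constant. By Lemma 3, there are then representations $\sigma$ arbitrarily near the inclusion with $\sigma(\Delta\cap B)$ unbounded. Fix a nonelementary one which maps $\Sigma$ bijectively to a Schottky set.

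Give the letters of $\Sigma^{\pm1}$ weight $\epsilon>0$ and the other generators weight $1$. Let $M(n)$ be the largest size of a $1$-separated set of images $\sigma(g)$, where $g\in\Delta\cap B$ has weight at most $n$. Put $\kappa_\sigma=\limsup n^{-1}\log M(n)$. The elements of weight at most $n$ lie in at most $e^{C_1n}$ cosets of $\Gamma$. Hence $\kappa_\sigma\le C_1$, independently of $\epsilon$.

Suppose that $\sigma$ maps $Y\subset\Delta\cap B_\rho$ bijectively to a Schottky set, and that the weights on $Y$ are at most $\lambda$. Apply (4) to $Y^j$ and sort the pairs by the length $k$ of their common prefix. By Lemma 2,
$$c(\#Y)^{2j}e^{-d\rho j}\le(\#Y)^j+\sum_{k<j}(\#Y)^{k+2}M\big(2(j-k)\lambda\big).$$
Letting $j\to\infty$ gives
$$\log\#Y\le\max\{d\rho,\ \kappa_\sigma\lambda+d\rho/2\}.\tag{5}$$

We first show that $\kappa_\sigma>0$. For every identity neighbourhood $U$, the set $\Delta\cap U$ generates $\Delta$ and has unbounded image. Since $U$ contains arbitrarily high powers of smaller neighbourhoods, each point of the sphere has infinitely many images under $\sigma(\Delta\cap U)$. Choose $b_k\in\Delta\cap U$ with $\sigma(b_k)^{\pm1}o\to\xi^\pm$ on the sphere. Choose $u_1,\dots,u_4\in\Delta\cap U$ with
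$$\sigma(u_1)\xi^+,\quad\sigma(u_2)\xi^+,\quad\sigma(u_3)\xi^-,\quad\sigma(u_4)\xi^-$$
distinct. For large $k$, the pair $\{u_1b_ku_3^{-1},u_2b_ku_4^{-1}\}$ has Schottky image. If $U$ is small then $d\rho<\log2$, and (5) gives $\kappa_\sigma>0$.

Now take $Y_1\subset\Delta\cap B$ realising $M(n)=e^{\kappa_\sigma n+o(n)}$ along a sequence of $n$. Put $i=\lfloor\theta n\rfloor$, where $0<dT\theta<\kappa_\sigma$. Restrict each of $\sigma(Y_1)$ and $\sigma(\Sigma^i)$ to one type and one unit interval of lengths, and form the products $w=yuh$ given by Lemma 1.

The point $\sigma(y)o$ lies near $[o,\sigma(w)o]$ at a prescribed distance from $o$. So knowing $\sigma(w)o$ to within distance $1$ leaves boundedly many choices for $y$, and then for $h$. The same holds for $\sigma(w)^{-1}o$. After thinning, Lemma 2 yields a set $Y$ with Schottky image and
$$\log\#Y\ge\kappa_\sigma n+\alpha Ti-o(n),\qquad\rho=Ti+O(1),\qquad\lambda=n+\epsilon i+O(1).$$
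Then (5) gives $(\alpha-d/2)T\le C_1\epsilon$, which is false for small $\epsilon$. $\Box$

### 2.3. Products and their growth.

By Theorem 2, a conjugate of $\Delta$ lies in $PSL(2,K)$ for a number field $K$. Each place $v$ gives a length $|g|_v$ and a base point $o_v$. Put $\mathrm{ht}(g)=\sum_v|g|_v$. Only a fixed finite set of places contributes.

At most $e^{C(R+1)}$ elements have height at most $R$. We also have *Liouville's inequality*: a nonzero value of a fixed integer polynomial in the entries of such elements is at least $e^{-C(R+1)}$ at each of these places.

Fix a small identity neighbourhood $U\subset B$, to be specified in §2.4.

**Lemma 4.** *For all large $j$ there is a set $S_j\subset\Delta\cap U$ of at least $e^{2j}$ elements, each of word length $O(j)$, with the following properties. For a suitable constant $C_2$, call $(a,s,b)\in\Delta\times S_j\times\Delta$ "straight" if*
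$$|asb|_v\ge|a|_v+|b|_v-C_2j\quad\text{for all }v.$$

1. *Given $a$ and $b$, the triple is straight for all but a proportion $e^{-j}$ of $s\in S_j$.*
2. *An element of $\Delta$ has at most $(R+1)^Ce^{Cj}$ straight factorisations with $\mathrm{ht}(a)\le R$.*

**Proof.** In a dense free subgroup of $\Delta$, choose noncommuting elements of $B_\rho$, where $d\rho<\log2$. Their $2^k$ positive words of length $k$ lie in $B_{\rho k}$. At least $c2^ke^{-d\rho k}$ of them lie in one set $V$ with $V^{-1}V\subset U$. Take $k$ to be a large multiple of $j$, and translate by the inverse of one of these words. This defines $S_j$.

Fix $a,b,v$, and suppose that $s$ and $s'$ both fail at $v$. By (1), the $(1,1)$ entries of $ksk'$ and $ks'k'$ are at most $e^{-C_2j/2}$. So the lower left entry of $k'^{-1}s^{-1}s'k'$ is at most $e^{(C-C_2/2)j}$. Any two such quotients $g,g'$ therefore satisfy
$$|\mathrm{tr}[g,g']-2|_v\le e^{(C-C_2/2)j}.$$
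If $C_2$ is large, Liouville's inequality forces $\mathrm{tr}[g,g']=2$. Then $\langle g,g'\rangle$ is a solvable subgroup of a free group, so $g$ and $g'$ commute. All the quotients thus lie in one cyclic subgroup, and only $O(j)$ elements $s$ fail. This proves the first property.

If $w=asb$ is straight, then $ao_v$ lies within $Cj$ of $[o_v,wo_v]$. Once the integer parts of the $|a|_v$ are fixed, any two candidates $a,a'$ have $\mathrm{ht}(a^{-1}a')\le Cj$. As $\#S_j\le e^{Cj}$, the second property follows. $\Box$

Fix $\epsilon\in(0,1)$. For a finite nonempty $Y\subset\Delta$ define
$$\mathrm{cost}(Y)=\log\#(\Gamma Y\Gamma/\Gamma)+\epsilon\max_Y\mathrm{ht}.$$
Cost is monotone and subadditive on product sets. By (3) it is invariant under inversion. A set of words of length $O(j)$ has cost $O(j)$. Put
$$N(n)=\max\{\#Y:\ Y\subset\Delta\cap B,\ \mathrm{cost}(Y)\le n\}.$$

**Lemma 5.** *The limit $\kappa=\kappa(\epsilon)=\lim n^{-1}\log N(n)$ exists and lies in $(0,1]$. With $C$ depending on $\epsilon$,*
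$$N(n)\le C(n+1)^Ce^{\kappa n}.\tag{6}$$

**Proof.** Apply Lemma 4 with a fixed $j$ to $YS_jY'$, and translate a fixed proportion of this set into $B$. This gives
$$N(n+n'+C)\ge c(n+1)^{-C}N(n)N(n').$$
Iterating with $n$ fixed gives both the limit and (6). The sets $S_j$ show that $\kappa>0$. Since $\#Y\le C\,\#(\Gamma Y\Gamma/\Gamma)$ for $Y\subset B$, we have $\kappa\le1$. $\Box$

### 2.4. Extremal sets can be spread evenly.

Let $t\to\infty$ along a sequence, and put $r=e^{-2t}$. Give $G$ a left invariant Riemannian metric, and let $\mathcal N_\rho(X)$ be the number of $\rho$-balls needed to cover $X$.

Consider probability measures $P=P_t$ on $\Delta$, supported in a fixed compact subset of $G$. Call the family *efficient* if there are $n=n_t$ with
$$\log(n+1)=o(t),\qquad\mathrm{cost}(\mathrm{supp}\,P)\le n,\qquad\max_gP(g)\le e^{-\kappa n+o(t)}.$$
Efficiency survives inversion and conditioning on sets of mass $e^{-o(t)}$. It also survives translation by bounded elements of word length $o(t)$.

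**Theorem 3.** *Along some sequence $t\to\infty$ there is an efficient family giving every $r$-ball mass at most $r^{3d-o(1)}$.*

Here $3d=\dim G$. We need two known results, stated for families of sets in a fixed compact subset of $G$.

* **Tao** [29, Theorem 6.10]. Suppose $\mathcal N_r(E)$ and $\mathcal N_r(E')$ are both $r^{-\beta+o(1)}$. Suppose the set of $(a,b,a',b')\in(E\times E')^2$ with $\mathrm{dist}(ab,a'b')\le r$ has $\mathcal N_r\ge r^{-3\beta+o(1)}$. Then there are $x$ and a symmetric set $A\ni1$, in a fixed compact set, such that $r^{-o(1)}$ left translates of $A$ cover $A^2$, and both $\mathcal N_r(A)$ and $\mathcal N_r(E\cap xA)$ are $r^{-\beta+o(1)}$.
* **de Saxcé** [27, Theorem 3.9]. There is an identity neighbourhood $U_0$ with the following property. Let $\beta<3d$ and $c>0$. Suppose $A\subset U_0$ satisfies $\mathcal N_r(A)\le r^{-\beta-o(1)}$, $\mathcal N_r(A^3)\le r^{-o(1)}\mathcal N_r(A)$, and $\mathcal N_\rho(A)\ge r^{o(1)}\rho^{-c}$ for all $\rho\ge r$. Then $A$ lies within $o(1)$ of a proper closed connected subgroup.

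We take $U$ with $U^2\subset U_0$.

**Proof of Theorem 3.** Let $\beta$ be the supremum of those $b$ for which some efficient family gives every $r$-ball mass at most $r^{b-o(1)}$. By conditioning and translating, we may support these families in $B$. A diagonal sequence then gives a family $P$ attaining $\beta$. Suppose that $\beta<3d$.

Partition $G$ into cells of diameter at most $r$, so that each $r$-ball meets boundedly many. Any efficient family gives at least half its mass to cells of mass at least $r^{\beta+o(1)}$. Otherwise, conditioning on the lighter cells along a subsequence would increase $\beta$. Condition $P$ on its heavy cells. Its support $E$ then has $\mathcal N_r(E)=r^{-\beta+o(1)}$.

Fix a large $j$. Let $Q$ be any efficient family, and let $g,g'$ be independent with laws $P,Q$. For all but a proportion $2e^{-j}$ of $s\in S_j$, the triple $(g,s,g')$ is straight with probability at least $1/2$. Call such $s$ *suitable*. By Lemma 4, the law of $gsg'$ conditioned on straightness is efficient. Hence two independent samples satisfy
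$$\mathbb P\{\mathrm{dist}(g_1sg_1',g_2sg_2')\le r\}\ge r^{\beta+o(1)}.\tag{7}$$

Take $Q=P$. Then Tao's theorem applies to $E$ and $sE$, and gives $x$ and $A$. The cells meeting $E\cap xA$ have total mass $r^{o(1)}$. Condition on them, so that $P$ is supported within $r$ of $xA$. The derivation of (7) applies equally to this new $P$.

Given $g_1,g_1',g_2'$, the event in (7) has probability at most $r^{\beta-o(1)}$. It is impossible unless $sg_2'$ lies within $O(r)$ of $A^2sg_1'$. So for each efficient $Q$ and suitable $s$ there is a bounded $y$ with
$$Q\{g':\ sg'\text{ lies within }O(r)\text{ of }A^2y\}\ge r^{o(1)}.\tag{8}$$

We use (8) twice. First let $\rho=\rho_t\in[r,1]$ be arbitrary, and let $Q$ be uniform on a set realising $N(c\log(1/\rho))$. If $c=c(\epsilon)$ is small, Liouville's inequality shows that its points are at least a constant times $\rho$ apart. So, uniformly in $\rho$,
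$$\mathcal N_\rho(A^2)\ge r^{o(1)}\rho^{-c\kappa}.\tag{9}$$

Next choose $f_1,f_2\in\Delta\cap U$ so that $\mathrm{tr}[f_1,f_2]-2$ is nonzero if $d=1$, and nonreal if $d=2$. On a proper closed connected subgroup this parameter is zero, respectively real. For $f\in\{1,f_1,f_2\}$, let $Q_f$ be the law of $fg^{-1}$, where $g$ has law $P$. Choose $s$ suitable for all three.

By (8), there is $A_f\subset A$ with $\mathcal N_r(A_f)\ge r^{-\beta+o(1)}$ such that $sfA_f$ lies within $O(r)$ of a right translate of $A^2$. Thus
$$\mathcal N_r(AsfA_f)\le r^{-o(1)}\mathcal N_r(A_f).$$
Take a maximal set of $x_i\in Asf$ for which the sets $x_iA_f$ are more than $2r$ apart. It has at most $r^{-o(1)}$ elements, and $Asf$ lies within $O(r)$ of $\bigcup x_iA^2$.

Now put
$$A'=(A^4\cap U_0)\cup\{s,sf_1,sf_2\}.$$
Multiplying from left to right, we see that $(A')^3$ lies within $O(r)$ of $r^{-o(1)}$ left translates of $A$. Splitting $A^2$ into boundedly many small pieces shows that $\mathcal N_\rho(A')\ge c\mathcal N_\rho(A^2)$ for all $\rho$. With (9), these are de Saxcé's hypotheses. So $f_1$ and $f_2$ lie within $o(1)$ of a proper closed connected subgroup, contrary to their choice. $\Box$

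### 2.5. Counting returns to a bounded set.

**Lemma 6.** *Let $h_1,h_2,h_1',h_2'\in G$ have lengths in $[\tau-1,\tau]$. The set*
$$\{w\in B_R:\ h_1^{-1}wh_2\in B_R,\ \ h_1'^{-1}wh_2'\in B_R\}$$
*is empty unless $(h_1|h_1')=(h_2|h_2')+O_R(1)$. Its Haar volume is $O_R(e^{-2d\tau+d(h_2|h_2')})$.*

**Proof.** Such a $w$ carries $(o,h_2o,h_2'o)$ to within $R$ of $(o,h_1o,h_1'o)$, which proves the first claim. If $w_0$ is one such element, then $w_0^{-1}w$ moves each of $o,h_2o,h_2'o$ by at most $2R$.

Up to bounded error, these three points lie at distances $L_1,L_2,L_3$ along rays from a common centre, with angles bounded below. Here $\sum L_i=2\tau-(h_2|h_2')+O(1)$. The element $w_0^{-1}w$ moves the centre a bounded distance. It moves the endpoint of the $i$th ray by $O_R(e^{-L_i})$ in the visual metric. The images of three boundary points are coordinates on $G$, so the volume is $O_R(\prod e^{-dL_i})$. $\Box$

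Fix $P$ from Theorem 3, with its parameter $n$. Let $\mu=\mu_t$ be finitely supported probability measures on $\Delta$, supported where $|h|\in[\tau-1,\tau]$ for some $\tau\le t$. Assume that
$$\mu\{h:(h^{-1}|x)\ge\ell\}\le e^{-d\ell/2+o(t)}\qquad(x\in G,\ \ell\ge0).\tag{10}$$
Attach a *label* $[h]$ to each $h$, and a weight $\psi>0$ to each label. Put
$$\Theta=\sup_{\ell\ge0}\ e^{d\ell/2}\sum_{[h]=[h'],\ (h|h')\ge\ell}\frac{\mu(h)\mu(h')}{\psi([h])}.$$

**Theorem 4.** *There are $Y\subset\Delta$ with $\mathrm{cost}(Y)\le2n+o(t)$, and a set $\mathcal T$ of triples $(w,[h_1],[h_2])$ with*
$$w=h_1yh_2^{-1}\in B,\qquad y\in Y,\qquad h_1,h_2\in\mathrm{supp}\,\mu,$$
*such that*
$$\sum_{(w,\xi_1,\xi_2)\in\mathcal T}\psi(\xi_1)\psi(\xi_2)\ge\Theta^{-2}e^{2\kappa n-o(t)}.$$
*If $\Delta\cap B$ is unbounded at a place $v$, we can also arrange that $h_1o_v$ and $h_2o_v$ lie within $o(t)$ of $[o_v,wo_v]$ and $[o_v,w^{-1}o_v]$ respectively.*

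**Proof.** Choose $j=o(t)$ so large that $\log t$, and the $o(t)$ errors in the exponents of (10) and of the bound in Theorem 3, are $o(j)$. For $i=1,2$ take $g_i$ with law $P$, $s_i$ uniform in $S_j$, and $h_i$ with law $\mu$, all independent. Put
$$y=g_1^{-1}s_1^{-1}s_2g_2,\qquad w=h_1yh_2^{-1},$$
and let $Y$ be the range of $y$. It lies in a fixed $B_R$. Applying (4) to $s_ig_ih_i^{-1}$ gives
$$\mathbb P\{w\in B\}\ge ce^{-d\tau}.$$

By Theorem 3, the probability that $y$ lies in a given set is at most $e^{o(j)}$ times the volume of its $r$-neighbourhood. Conjugation by an element of $B_{2\tau}$ expands distances by at most $C/r$. So passing to $r$-neighbourhoods below only enlarges the constant $R$ in Lemma 6.

Let $D(y)=\mathbb P\{w\in B\mid y\}$. Apply Lemma 6 to the inverses of the $h_i,h_i'$, and use (10). This gives
$$\mathbb E\,D(y)^2\le e^{o(j)}\sum_{\ell=0}^{\lceil\tau\rceil}e^{-2d\tau+d\ell}\big(e^{-d\ell/2}\big)^2=e^{-2d\tau+o(j)}.$$
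Call an outcome *good* if $w\in B$ and $(g_1^{-1}s_1^{-1},s_2,g_2)$ is straight. By Lemma 4 and Cauchy–Schwarz, the other outcomes with $w\in B$ have probability at most $e^{-j/2+o(j)-d\tau}$. So good outcomes have probability at least $ce^{-d\tau}$.

Let $\pi(w,\xi_1,\xi_2)$ be the probability of a good outcome with the given product and labels. Let $\mathcal T$ be its support. Consider two independent good outcomes giving the same triple. The first outcome and $h_1',h_2'$ determine $y'=h_1'^{-1}wh_2'$, which must lie in $B_R$. By Lemma 4 and efficiency, the probability of obtaining this $y'$ from a straight triple is at most $e^{-2\kappa n+o(t)}$.

The substitution $y\mapsto w$ preserves Haar measure. Lemma 6 therefore gives
$$\sum_{\mathcal T}\frac{\pi^2}{\psi(\xi_1)\psi(\xi_2)}\le e^{-2\kappa n+o(t)}\sum_{\ell=0}^{\lceil\tau\rceil}e^{-2d\tau+d\ell}\big(\Theta e^{-d\ell/2}\big)^2=\Theta^2e^{-2\kappa n-2d\tau+o(t)}.$$
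Since $\sum\pi\ge ce^{-d\tau}$, Cauchy–Schwarz proves the inequality.

For the last assertion we modify $P$ and $\mu$ just after choosing $j$. Take $b\in\Delta\cap B$ with $|b|_v$ large. Lemma 1 gives $u$ with $|(bu)^k|_v\ge k(|b|_v-C)$. A word of length at most $Ck$ returns $(bu)^k$ to $B$, with $C$ independent of $b$. So there are $f_k\in\Delta\cap B$ of word length $O(k)$ with $|f_k|_v\ge k$.

Let $C_3$ be large. Condition $P$ on a set of mass at least $1/2$ and, if necessary, translate it on the right by some $f_k$ with $k=O(j)$. This arranges $|g|_v\ge2C_3j$. Next restrict $g$ and $h^{-1}$ to single types, and translate $P$ as in Lemma 1. We obtain
$$|g|_v\ge C_3j,\qquad|gh^{-1}|_v\ge|g|_v+|h|_v-C$$
on the supports. Efficiency is preserved. The bound on balls, (10) and $\Theta$ worsen only by constant factors.

For a good outcome, the points $o_v,\ h_1o_v,\ h_1g_1^{-1}o_v,\ h_1yo_v,\ wo_v$ now form a chain with Gromov products $O(j)$. The assertion follows. $\Box$

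### 2.6. The ambient arithmetic group.

Write $L^{(2)}$ for the subgroup of $L$ generated by squares. It has finite index when $L$ is finitely generated.

**Theorem 5.** *There are a quaternion algebra $\mathcal A$ over a number field $k$ and a maximal order $\mathcal O$ such that $\Lambda=P\mathcal O^1$ is an arithmetic lattice in $G$, with $H^{(2)}\subset\Lambda$ and $\Delta^{(2)}\subset P\mathcal A^1$.*

**Proof.** Suppose that $H$ and $\Delta\cap B$ are both unbounded at a place $v$. Let $h$ be uniform in $\Sigma^i$, where $i=\lfloor t/T\rfloor$. The semigroup generated by $\Sigma$ is Zariski dense and unbounded at $v$. Positivity of the Lyapunov exponent and the large deviation estimates for random matrix products [2, Chapters 4 and 14] give $a,a'>0$ with
$$\mathbb P\{|h|_v\ge ai\}\to1,\qquad\sup_x\mathbb P\{(h|x)_v\ge ai/2\}\le e^{-a'i}$$
for large $i$.

Let $\mu$ be the law of $h$ conditioned on $|h|_v\ge ai$ and on the likeliest unit interval for $|h|$. Conditioning costs a factor $O(t)$, so (2) gives (10).

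Partition the sphere of radius $ai$ about $o_v$ into cells of diameter at most $1$, so that an $R$-ball meets at most $e^{C(R+1)}$ of them. Label $h$ by the cell which $[o_v,ho_v]$ crosses, and take $\psi=1$. Then
$$\Theta\le e^{o(t)}\sup_\ell e^{d\ell/2}\min\{e^{-\alpha\ell},e^{-a'i}\}\le e^{-c_1t+o(t)},$$
where $c_1=a'(1-d/(2\alpha))/T>0$.

By the last assertion of Theorem 4, each $w$ belongs to at most $e^{o(t)}$ triples. So the set $W\subset B$ of these $w$ satisfies
$$\#W\ge e^{2\kappa n+2c_1t-o(t)}.$$
On the other hand $W\subset\Gamma Y\Gamma$, so $\mathrm{cost}(W)\le2n+C\epsilon t+o(t)$. By (6), $2c_1\le C\epsilon$. Neither constant depends on $\epsilon$, so this is false for small $\epsilon$.

Let $k=\mathbb Q(\mathrm{tr}^2\Delta)$ and $k_H=\mathbb Q(\mathrm{tr}^2H)$ be the invariant trace fields. By Lemma 3, $H$ is bounded at all finite places. It is also bounded under every embedding whose restriction to $k$ is neither the identity nor complex conjugation.

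An embedding of $k$ which fixes $k_H$ leaves $H$ unbounded, so it is one of these two. If $d=1$ they coincide. If $d=2$ then $k_H$ is not real, since otherwise $H^{(2)}$ preserves a circle and $\delta(H)\le1$. In both cases $k=k_H$.

Hence $H$ and $\Delta$ have the same invariant quaternion algebra $\mathcal A$. All other embeddings of $k$ are real, and $\mathcal A$ is ramified at them. As $H$ has integral traces, $H^{(2)}$ lies in a maximal order. These are the conditions for arithmeticity [21, Chapters 3 and 8]. $\Box$

Now repeat the set-up of §2.1, starting from $\Gamma\cap\Delta^{(2)}\cap\Lambda$ and $\mathcal C=\Delta^{(2)}$. We may therefore assume from here on that
$$\Gamma\subset\Lambda,\qquad\Delta\subset P\mathcal A^1.$$
The argument about embeddings just given shows that the new $\Gamma$ also has invariant trace field $k$.

### 2.7. Infinite volume forces slow growth.

For $a\in\Delta$, let $\deg a=\#(\Lambda\backslash\Lambda a\Lambda)$. Let $T_a$ be the Hecke operator on $L^2(\Lambda\backslash G)$, normalised to fix constants. We use two standard results.

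* On functions of mean zero, $\|T_a\|\le C(\deg a)^{-c}$. This follows from the Jacquet–Langlands correspondence and the Gelbart–Jacquet bound [15]; see [12].
* For any finite set $S$ of finite places, the closure of the lift of $\Gamma$ in $\prod_{v\in S}\mathcal O_v^1$ is open. This is strong approximation [30], which applies since the invariant trace field of $\Gamma$ is $k$.

Take $S$ so that $\Delta$ is integral outside $S$. Then every $\Gamma$-orbit in $\Lambda\backslash\Lambda a\Lambda$ has at least $c\deg a$ elements. Also, $\deg a$ is comparable to a product of sizes of spheres in the trees at $S$. So only $O(R^2)$ elements of $\Delta\cap B$ have degree at most $R$.

**Theorem 6.** *If $\Gamma$ has infinite covolume, there is $\kappa_0<1$ such that $\kappa(\epsilon)\le\kappa_0$ for all $\epsilon$.*

**Proof.** Let $Y\subset\Delta\cap B$ be finite, and let $q=\#(\Gamma\backslash\Gamma Y\Gamma)$. It suffices to prove that $(\#Y/q)^2\le C(\#Y)^{-c}$. After discarding at most half of $Y$, every $T_y$ has norm at most $\eta=C(\#Y)^{-c}$ on functions of mean zero.

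Let $E\subset B_2$ be measurable, and put $\phi(x)=\sum_{\lambda\in\Lambda}1_E(\lambda x)$. Then $\phi\le C$ and
$$\sum_{y\in Y}1_E(yx)\le\sum_{a\in\Gamma\backslash\Gamma Y\Gamma}\phi(ax).$$
The average of $\phi(ax)$ over $\Gamma\backslash\Gamma y\Gamma$ is at most $C\,T_y\phi(x)$, by the bound on orbits. Integrating over $E$ gives
$$\frac1q\sum_{y\in Y}\mathrm{vol}(E\cap y^{-1}E)\le C\,\mathrm{vol}(E)\big(\mathrm{vol}(E)+\eta\big).\tag{11}$$

For large $R$ put
$$\chi(g)=\min\{1,e^{-2d(|g|-R)}\},\qquad\omega(g)=\int_G\chi(gx)\chi(x)\,dx,\qquad Z=\sum_{\gamma\in\Gamma}\omega(\gamma).$$
Translation by $B_2$ on either side changes $\omega$ by a factor bounded independently of $R$. We have $\omega\le Ce^{dR}$, whereas
$$Z=\int_{\Gamma\backslash G}\Big(\sum_\gamma\chi(\gamma x)\Big)^2dx\ge ce^{2\alpha R}.$$
So $\sup\omega/Z\to0$ as $R\to\infty$.

The probability measure $\omega/Z$ on $\Gamma$ is a mixture of laws of $\gamma_1\gamma_2^{-1}$, where $\gamma_1,\gamma_2$ are independent with weights proportional to $\chi(\gamma_ix)$. Let $\bar Y$ be the image of $Y$ in $\Gamma\backslash\Gamma Y\Gamma$. By Cauchy–Schwarz, the expected size of $\bar Y\gamma_1\cap\bar Y\gamma_2$ is at least $(\#\bar Y)^2/q$. Hence
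$$\Big(\frac{\#Y}q\Big)^2\le\frac C{qZ}\sum_\gamma\omega(\gamma)\,\#\{y\in Y:y\gamma\in\Gamma B\}.$$

Let $E_g=\{x\in B_2:xg\in\Gamma B_2\}$. Suppose $y\gamma\in\Gamma B$ and $g=x^{-1}\gamma x'$ with $x,x'\in B$. Then both $x$ and $yx$ lie in $E_g$. Integrating over $x,x'$ and using (11), we get
$$\Big(\frac{\#Y}q\Big)^2\le\frac CZ\int_G\omega(g)\,\mathrm{vol}(E_g)\big(\mathrm{vol}(E_g)+\eta\big)\,dg.$$
Unfolding also gives $\int\omega(g)\,\mathrm{vol}(E_g)\,dg\le CZ$.

The function $\mathrm{vol}(E_g)$ is bounded by a matrix coefficient of $L^2(\Gamma\backslash G)$, which has no nonzero invariant vector. By the Howe–Moore theorem [17], it tends to zero as $g\to\infty$. Compact sets of $g$ contribute nothing as $R\to\infty$, because $\sup\omega/Z\to0$. Thus $(\#Y/q)^2\le C\eta$. $\Box$

### 2.8. Completion of the proof.

Suppose that $\Gamma$ has infinite covolume, and choose $p\in(1,2)$ with $p\kappa_0<1$.

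Choose a finitely supported probability measure $\nu$ on $\Delta$ whose support contains $1$ and the generators, and whose image in $\Delta/\Gamma$ is $\Gamma$-invariant. This is possible because the $\Gamma$-orbits in $\Delta/\Gamma$ are finite. The image of each $\nu^{*m}$ is then $\Gamma$-invariant too.

Since $\Delta$ is not discrete, it is unbounded at some finite place. It acts nonelementarily on the tree there, while $\Gamma$ fixes a vertex. An invariant mean on $\Delta/\Gamma$ would give an invariant probability measure on the compactified tree, which is impossible. So left convolution by $\nu$ has norm less than $1$ on $\ell^2(\Delta/\Gamma)$. By interpolation, its norm on $\ell^p(\Delta/\Gamma)$ is at most $e^{-c_2}$ for some $c_2>0$.

Let $\mu_0$ be the uniform measure on $\Sigma^{\lfloor t/(3T)\rfloor}$, conditioned on the likeliest unit interval $[\tau_0-1,\tau_0]$ of lengths. Then $\tau_0\ge ct$, and $\mu_0$ satisfies (2) up to a factor $O(t)$.

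Put $m=\lfloor\theta t\rfloor$ with $\theta>0$ small. Take independent $a,b$ with law $\mu_0$ and $g$ with law $\nu^{*m}$. Set
$$h=agb,\qquad[h]=h\Gamma=ag\Gamma.$$
By $\Gamma$-invariance, *the label is independent of $a$*, and its law $\psi$ is that of $g\Gamma$.

The event $\mathcal E=\{(a^{-1}|gb)\le m\}$ has probability tending to $1$. On it, $(h|a)$ and $(h^{-1}|b^{-1})$ are at least $\tau_0-Cm$. So $\mathcal E$ and $(h|x)\ge\ell$ together imply
$$(a|x)\ge\min\{\ell,\tau_0-Cm\}-C,\qquad\big(b\,\big|\,(ag)^{-1}x\big)\ge\ell-\tau_0-Cm.$$
Apply (2) first to $b$ and then to $a$. Given the label, the probability of this event is at most $e^{-\alpha\ell+o(t)}$ when $\ell\le\tau_0-Cm$. For larger $\ell$ it is at most $e^{-\alpha(\ell-2Cm)+o(t)}$.

Since $\alpha>d/2$, we can fix $\theta$, independently of $\epsilon$, so that $|h|\le t$ and
$$\mathbb P\big\{\mathcal E,\ (h|x)\ge\ell\ \big|\ [h]=\xi\big\}\le e^{-d\ell/2+o(t)}$$
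for all $x,\ell,\xi$. The same argument, without the label, applies to $h^{-1}$. Let $\mu$ be the law of $h$ conditioned on $\mathcal E$ and on the likeliest unit interval of lengths. Then (10) holds and $\Theta\le e^{o(t)}$.

Take $Y$ and $\mathcal T$ from Theorem 4, and let $W\subset B$ be the set of products $w$ which occur. With $g_1,g_2$ independent of law $\nu^{*m}$, define
$$\Phi(w)=\mathbb P\{g_1^{-1}wg_2\in\Gamma Y\Gamma\}.$$
This function is $\Gamma$-invariant on both sides, and Theorem 4 gives
$$\sum_{w\in W}\Phi(w)\ge e^{2\kappa n-o(t)}.\tag{12}$$

The function $\Phi_1(w)=\mathbb P\{wg_2\in\Gamma Y\Gamma\}$ is also invariant on both sides, with values in $[0,1]$. By (3), its sum over $\Delta/\Gamma$ is $\#(\Gamma Y\Gamma/\Gamma)$. As $\Phi=\nu^{*m}*\Phi_1$, it follows that
$$\sum_{\Delta/\Gamma}\Phi^p\le e^{-c_2m}\,\#(\Gamma Y\Gamma/\Gamma).$$
For $\lambda=\frac12,\frac14,\dots$, let $W_\lambda$ be the part of $W$ where $\lambda<\Phi\le2\lambda$. If it is nonempty, then
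$$\mathrm{cost}(W_\lambda)\le2n+p\log(1/\lambda)-c_2m+C\epsilon t+o(t).$$
Apply (6), and sum over $\lambda$ using $p\kappa\le p\kappa_0<1$. We obtain
$$\sum_{w\in W}\Phi(w)\le\sum_\lambda2\lambda\,\#W_\lambda\le e^{\kappa(2n-c_2m+C\epsilon t)+o(t)}.$$

Since $\kappa>0$, comparison with (12) gives $c_2\theta\le C\epsilon$. None of $c_2,\theta,C$ depends on $\epsilon$, so this is false for small $\epsilon$.

Hence $\Gamma$ has finite index in $\Lambda$. The original discrete group contains this arithmetic lattice, and is therefore an arithmetic lattice itself. This proves Theorem 1. $\Box$

## 3. Cusps, surface subgroups and two parabolic generators.

The limit set of a discrete group is invariant under its commensurator. So an infinite discrete group with dense commensurator has full limit set. We combine this with a result of Dal'Bo, Otal and Peigné [13]: if $H<\Gamma$ is of divergence type and has strictly smaller limit set, then $\delta(\Gamma)>\delta(H)$.

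**Corollary 1.** *A Fuchsian group with a parabolic element and dense commensurator is commensurable with a conjugate of $PSL(2,\mathbb Z)$.*

**Proof.** A cyclic parabolic group is of divergence type with exponent $1/2$, so Theorem 1 applies. An arithmetic Fuchsian group with a cusp is commensurable with a conjugate of the modular group. $\Box$

**Corollary 2.** *Let $\Gamma$ be a Kleinian group whose commensurator is dense in $PSL(2,\mathbb C)$. Either $\Gamma$ is an arithmetic lattice, or all its finitely generated subgroups are virtually free. In particular, $\Gamma$ is an arithmetic lattice if it contains $\mathbb Z^2$ or the fundamental group of a closed hyperbolic surface.*

**Proof.** Suppose $\Gamma$ is not an arithmetic lattice, so that $\delta(\Gamma)\le1$. Let $H<\Gamma$ be finitely generated and not virtually cyclic. By tameness [9] and [10], $H$ is geometrically finite. It is therefore of divergence type, and its limit set is not the whole sphere [28]. Thus $\delta(H)<\delta(\Gamma)\le1$. This excludes rank two parabolic subgroups, and the limit set of $H$ has dimension less than $1$. By [11], $H$ is virtually free. $\Box$

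Finally we return to the groups $\Gamma_z$. Take $G=PSL(2,\mathbb R)$ if $z$ is real, and $G=PSL(2,\mathbb C)$ otherwise. A nondiscrete $\Gamma_z$ is dense in $G$.

**Theorem 7.** *Suppose that $\Gamma_z$ is not discrete, and commensurates a discrete group $\Gamma<G$ with $\delta(\Gamma)>d/2$. Then $k=\mathbb Q(z)$ is $\mathbb Q$ or imaginary quadratic, and $\Gamma$ is commensurable with $PSL(2,\mathcal O_k)$.*

**Proof.** By Theorem 1, $\Gamma$ is arithmetic. Let $k'$ and $\mathcal A$ be its field and quaternion algebra. Its commensurator lies in $P\mathcal A^\times$ [21], so $\mathcal A$ contains a scalar multiple of each generator of $\Gamma_z$. Taking traces shows that the scalars lie in $k'$. The product of the generators has trace $2+z$, so $z\in k'$ and $\mathcal A=M_2(k')$.

Since $\mathcal A$ must ramify at all the other archimedean places, there are none. So $k'$ is $\mathbb Q$ or imaginary quadratic, and it equals $k$. $\Box$

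For example, let $z$ be imaginary quadratic with $\Gamma_z$ nondiscrete. Then its subgroup of integral matrices either has finite index in the Bianchi group, or is locally virtually free with critical exponent at most $1$.
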